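\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,enumerate}

\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\CL{{\cal L}}
\def\CN{{\cal N}}
\def\CP{{\cal P}}
\def\CS{{\cal S}}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\eps{\varepsilon}
\def\Cer{\operatorname{Cer}}
\def\End{\operatorname{End}}
\def\Sym{\operatorname{Sym}}
\def\SL{\operatorname{SL}}
\def\GL{\operatorname{GL}}
\def\tr{\operatorname{tr}}
\def\sh{\operatorname{sh}}
\def\hgt{\operatorname{ht}}
\def\dv{\operatorname{div}}
\def\dist{\operatorname{dist}}
\def\prf{\noindent{\bf Proof: }}
\def\qed{\hfill$\square$\medskip}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Ceresa cycles of modular curves\\ in the Griffiths group}
\author{Claude}
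\date{Autonomous unpublished manuscript}
\maketitle

MSC: {\bf 14C25}, 11G18, 14G40

{\bf Abstract:}
It is shown that for all but finitely many congruence subgroups $\Ga$ of $\SL_2(\Z)$ the Ceresa cycle of the modular curve $X_\Ga$ has infinite order modulo algebraic equivalence. In prime level $p$, its Hecke translates are shown to generate a subgroup of rank $\gg p$ in the Griffiths group of $J_0(p)$. The proofs compare the height of the Gross--Schoen cycle with the heights of its Chow--Heegner points.

{\small\tableofcontents}

\section*{Introduction}

The Ceresa cycle of a curve is homologically trivial, but for a very general curve of genus at least three it has infinite order modulo algebraic equivalence \cite{Ce}. The first explicit example was the Fermat quartic $X_0(64)$ \cite{Ha,Bl}, and many curves with suitable bad reduction have recently been added \cite{SS}. For modular curves the progress has concerned \emph{rational} equivalence. Towards a conjecture of Qiu \cite{Qi}, it is proved in \cite{KLQY} for $\Ga(2)\cap\Ga_1(2N)$, and in \cite{LR} for $\Ga_0(N)$, that the Ceresa cycle is non-torsion in the Chow group once $N$ is large. Both papers exhibit a non-torsion Chow--Heegner point \cite{DRS}, also called a \emph{shadow} \cite{ELS}. Algebraically trivial cycles have such shadows too, so this says nothing about the Griffiths group. To our knowledge that question has been settled only for individual modular curves and their covers, and was open for $X_0(p)$ with $p$ large.

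We have four aims:
\begin{itemize}
\item to bound the height of an algebraically trivial one-cycle on a modular Jacobian by the heights of its shadows,
\item to bound the Gross--Schoen height of modular curves of prime power level from below,
\item to prove that for all but finitely many congruence subgroups $\Ga\subset\SL_2(\Z)$ the Ceresa cycle of $X_\Ga$ has infinite order modulo algebraic equivalence, and
\item to prove that its Hecke translates on $J_0(p)$ have rank $\gg p$ modulo algebraic equivalence.
\end{itemize}

The first item starts from the principle of Beilinson and K\"unnemann \cite{Be,Ku} that the height of an algebraically trivial cycle is a N\'eron--Tate height. On a modular Jacobian the shadows account for all of this height, and the Hodge index theorem shows that they are small. So, if the Ceresa cycle is algebraically trivial, then the Gross--Schoen height is $o(\omega^2)$, where $\omega$ is the admissible dualizing sheaf. The second item shows that this height is at least $\frac12\omega^2$. For $X_0(N)$ with $N$ squarefree and prime to $6$, a precise asymptotic formula is given in \cite{JKSS}, following \cite{AU,MU}. We also need arbitrary subgroups of $\SL_2(\Z/p^k)$, including $p=2,3$, and we treat them by potential theory, without determining the stable model. The third item, Theorem \ref{main}, follows by comparing the first two. It covers $X_0(N)$, $X_1(N)$ and $X(N)$ for all large $N$. The last item, Theorem \ref{rank}, comes from applying the same comparison to the Hecke components of the cycle.

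\section{Algebraically trivial cycles}

\subsection{Heights}
Varieties are defined over $\overline\Q\subset\C$ and cycles have rational coefficients. Thus a cycle is \emph{algebraically trivial} if a non-zero multiple of it is algebraically equivalent to zero. This is the same condition over $\overline\Q$ and over $\C$.

We use integrable adelic line bundles \cite{Z2}, written additively. The symbol $\sum_v$ denotes the sum over the places of a large number field $F$ with the weights $[F_v:\Q_v]/[F:\Q]$, and $|\cdot|_v$ extends the usual absolute value of $\Q$. Nef bundles have non-negative curvature measures and intersection numbers. For $Y$ of dimension $n$ and a rational section $s$ of $M_0$ one has \cite{CT}
\begin{equation}\label{ind}
M_0\cdots M_n[Y]=M_1\cdots M_n[\dv s]-\sum_v\int_{Y_v}\log\|s\|_v\,c_1(M_1)\cdots c_1(M_n).
\end{equation}

Let $X$ be a smooth projective curve of genus $g\ge2$ with Jacobian $J$. Fix a class $\xi$ such that $(2g-2)\xi$ is canonical, and embed $X$ in $J$ by $x\mapsto x-\xi$. The \emph{Ceresa cycle} is $\Cer(X)=X-[-1]_*X$. Modulo algebraic equivalence it does not depend on the base point. If $X\to X'$ is finite, then $\Cer(X)$ is pushed forward to a non-zero multiple of $\Cer(X')$ modulo algebraic equivalence. So algebraic triviality passes from $X$ to $X'$.

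Put $H=H^1(J,\Q)$ and $E=\End(J)\otimes\R$, and let $\tr$ be half the trace on $H$. Let $E^+$ be the space of Rosati symmetric elements, with the inner product $\tr(TT')$. Each $T\in E^+$ defines a symmetric real line bundle $\Theta_T$ with its canonical metrics, $\Theta_1$ being the principal polarization. It is nef if $T\ge0$. Its restriction $\theta_T$ to $X$ has degree $\tr T$. On $J\times J$ put
$$
\CP_T=(p_1+p_2)^*\Theta_T-p_1^*\Theta_T-p_2^*\Theta_T,\qquad\CP=\CP_1.
$$
The height function of $\CP$ is the N\'eron--Tate pairing $\langle x,y\rangle$. We write $|x|^2=\langle x,x\rangle$.

Let $\omega$ be the admissible dualizing sheaf \cite{Z1}. It is nef, and its curvature is $(2g-2)\mu_v$, where $\mu_v$ is the admissible probability measure. Let $G=G_v$ be the Green function with mean zero for $\mu_v$, in the sign convention which makes it a positive semidefinite kernel. With $\bar\xi=\omega/(2g-2)$, adjunction gives $\theta_1=g\bar\xi-\frac12\bar\xi^2$, where the last term is a constant metric on the trivial bundle. Hence
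\begin{equation}\label{ht1}
\theta_1\cdot\bar\xi=(g-\tfrac12)\,\bar\xi^2\le\omega^2/g.
\end{equation}
The Hodge index theorem says that $M^2\le-|M|^2$ for every integrable $M$ of degree zero on $X$.

Let $h(X)$ be the height of the Gross--Schoen cycle \cite{GS} with base point $\xi$. Zhang \cite[Theorems 1.3.1 and 2.3.5]{Z3} proved that
\begin{equation}\label{zhang}
h(X)=-\CP^3[X\times X]=\frac{2g+1}{2g-2}\,\omega^2-\sum_v\varphi_v.
\end{equation}
At a finite place, $\varphi_v$ vanishes for good reduction. In general we drop the non-positive terms from Zhang's formula for it and get
\begin{equation}\label{phifin}
\varphi_v\le\frac{5g+1}2\int G(x,x)\,d\mu_v(x),
\end{equation}
the integral being over the reduction graph. At an infinite place, $\varphi_v$ is a positive absolute constant times the integral of $G$ against the measure $|\sum_i\alpha_i(x)\overline{\alpha_i(x')}|^2$, where $(\alpha_i)$ is an orthonormal basis of holomorphic differentials. Both marginals of this measure equal $g\mu_v$.

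\subsection{A pairing on one-cycles}
For one-cycles $Z,W$ on $J$ put $[Z,W]=\CP^3[Z\times W]$. For $T\in E^+$ the \emph{shadow} $\sh_T(Z)\in J(\overline\Q)\otimes\R$ is the sum of the points of the zero-cycle $\Theta_T\cdot Z$. In particular $\sh_T(X)=\theta_T-(\tr T)\xi$. Both $[Z,W]$ and $\sh_T(Z)$ change sign when $[-1]_*$ is applied to $Z$.

\begin{lemma}
The number $[Z,W]$ depends only on the rational equivalence classes of $Z$ and $W$.
\end{lemma}
\prf
Let $S$ be a surface and $W$ a curve in $J$. For rational $\lambda>0$ put $Q=\lambda^{-1}p_1^*\Theta_1+\lambda p_2^*\Theta_1$. The bundles $Q\pm\CP$ are nef, since they are positive multiples of pull-backs of $\Theta_1$ under maps $(x,y)\mapsto ax\pm by$. Write $2\CP$ as their difference and expand. It follows that at each place the measure $c_1(\CP)^3$ on $S\times W$ has total variation at most the degree of $Q$ on $S\times W$. This degree is a constant times $\lambda^{-1}$, so the measure is zero. Now apply (\ref{ind}) to the trivial bundle and a rational function on $S$.
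\qed

Let $Z$ be algebraically trivial. Then $Z$ is rationally equivalent to $\alpha(D)$, where $D$ is a divisor of degree zero on a smooth connected projective curve $C$, and $\alpha$ is a two-cycle on $C\times J$ whose components dominate $C$. Put $V=H^1(C,\Q)$. The cycle $\alpha$ induces a morphism of Hodge structures
$$
a:\ {\textstyle\bigwedge^3}H=H^3(J,\Q)\ \to\ V(-1).
$$
Let $L_T:H_\R\to\bigwedge^3H_\R$ be the product with the class of $\Theta_T$. We give all these spaces the Hodge metrics coming from the principal polarizations. The adjoint of a morphism of Hodge structures is again such a morphism. We identify self-adjoint Hodge endomorphisms of $V$ with symmetric endomorphisms of the Jacobian $J_C$. The next lemma is a form of the principle of \cite{Be,Ku}.

\begin{lemma}\label{NT}
One has
$$
[Z,Z]=\pm6\,\langle aa^*D,D\rangle,\qquad|\sh_T(Z)|^2=\langle aL_TL_T^*a^*D,D\rangle.
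$$
\end{lemma}
\prf
The components of $\alpha\times\alpha$ are flat over $C\times C$. Hence the function $(s,t)\mapsto[\alpha(s),\alpha(t)]$ is a Weil height for the Deligne pairing of three copies of $\CP$, see \cite[\S4]{YZ}. The cohomology class of this line bundle is, up to sign, $(a\otimes a)(\CP^3)$. The class of $\CP$ is the tensor in $H\otimes H$ given by the polarization, so $\CP^3$ is $\pm6$ times the analogous tensor for $\bigwedge^3H$. Thus the line bundle corresponds to the endomorphism $\pm6aa^*$ of $J_C$, and it is determined by this up to pull-backs from the two factors.

Fix $o\in C$. It follows that
$$
[\alpha(D_1),\alpha(D_2)]\mp6\langle aa^*D_1,D_2\rangle
$$
is bounded for $D_1=s-o$ and $D_2=t-o$. By the previous lemma this expression is a bi-additive function on $J_C(\overline\Q)^2$. Every point of $J_C$ is a sum of a bounded number of points $s-o$. So the function is bounded, hence zero.

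For rational $T$, the correspondence $\alpha\cdot\Theta_T$ induces a homomorphism $\phi:J_C\to J$, up to denominators, with $\phi(D)=\sh_T(Z)$. It acts on cohomology by $aL_T$. This gives the second formula, which extends to real $T$ by bilinearity.
\qed

\subsection{Hodge structures of level one}\label{hodge}
For a newform $f$ of weight two let $A_f$ be the attached abelian variety. We call $J$ \emph{modular} if it is isogenous to a product of abelian subvarieties of various $A_f$.

The space $H^1(A_f,\C)$ is the sum of the Hecke eigenplanes $H_{f'}$, where $f'$ runs through the conjugates of $f$. Each has Hodge type $(1,0)+(0,1)$. So the second exterior power of $H^1(A_f,\Q)$ over the coefficient field has type $(1,1)$, and the Hodge group acts on $H_f$ with determinant one. As this group is connected and reductive, its image is $\SL(H_f)$ or a torus. In the second case $A_f$ is of CM type. This happens exactly when $f$ has complex multiplication by an imaginary quadratic field, and then $A_f$ is isogenous to a power of an elliptic curve with complex multiplication by that field \cite{Sh,R2}.

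For modular $J$, every irreducible constituent of $H_\C$ under the Hodge group is therefore one of the following:
\begin{itemize}
\item a \emph{plane} $H_f$, with $f$ not of CM type, or
\item a \emph{line}, namely one of the two mutually dual eigenlines in the cohomology of a CM elliptic curve.
\end{itemize}
By Goursat's lemma, pairwise non-isomorphic planes are acted on by independent factors $\SL_2$. We write $m$ for the largest multiplicity of an irreducible constituent of $H_\C$.

From now on $\sum_T$ denotes the sum over an orthonormal basis of $E^+$.

\begin{proposition}\label{level}
Let $J$ be modular and let $\CN\subset\bigwedge^3H$ be a rational Hodge substructure without a component of type $(3,0)$. Then $\|n\|^2\le\sum_T\|L_T^*n\|^2$ for every $n\in\CN_\R$.
\end{proposition}
\prf
Identify exterior powers isometrically with spaces of alternating tensors. Let $\pi_{ij}$ be the orthogonal projection of $H_\C^{\otimes3}$ onto the tensors that are invariant under the Hodge group acting on the factors $i$ and $j$. Put $\pi=\pi_{12}+\pi_{13}+\pi_{23}$. The $\Theta_T$ form an orthonormal basis of the Hodge classes in $\bigwedge^2H_\R$, and $(n,\Theta_T\wedge x)=\sqrt3\,(n,\Theta_T\otimes x)$ for alternating $n$. Hence
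$$
\sum_T\|L_T^*n\|^2=3\|\pi_{12}n\|^2=(\pi n,n).
$$
Call an irreducible constituent of $H_\C^{\otimes3}$ \emph{small} if none of its conjugates under ${\rm Aut}(\C)$ has a component of type $(3,0)$ or $(0,3)$. Then $\CN_\C$ is a sum of small constituents. Decompose $H_\C$ orthogonally into irreducibles. It suffices to show that $\pi\ge1$ on the sum of the small constituents of each product $W_1\otimes W_2\otimes W_3$ of these. Up to order there are four cases.

Suppose no two of the $W_i$ are dual. Then the product is irreducible, and lines which belong to the same field have the same type. Any set of at most three imaginary quadratic fields is linearly disjoint. So an automorphism of $\C$ gives all the lines the type $(1,0)$, and the product is not small.

If $W_1,W_2$ are dual lines, then $\pi_{12}=1$.

If $W_1\cong W_2$ are planes and $W_3\not\cong W_1$, then $\Sym^2W_1\otimes W_3$ is irreducible and not small. On its complement $\pi_{12}=1$.

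Finally, let the $W_i$ be three isomorphic planes. Then $\Sym^3W_1$ is not small, and $\pi_{ij}=\frac12(1-(ij))$. On the complement of $\Sym^3W_1$ the three transpositions sum to zero, so $\pi=\frac32$ there.
\qed

\subsection{The size of the shadows}
\begin{theorem}\label{crit}
If $J$ is modular and the one-cycle $Z$ is algebraically trivial, then
$$
\big|[Z,Z]\big|\le6\sum_T|\sh_T(Z)|^2.
$$
\end{theorem}
\prf
Proposition \ref{level} applies to $\CN=a^*V$. It shows that $\sum_TaL_TL_T^*a^*-aa^*$ is positive semidefinite. A positive semidefinite $A\in\End(J_C)\otimes\R$ is the square of a symmetric element, so $\langle AD,D\rangle\ge0$. Now use Lemma \ref{NT}.
\qed

For $A\in E^+$ put $\hgt(A)=\theta_A\cdot\bar\xi$. If $A\ge0$, then $\hgt(A)$ and $\theta_A^2$ are non-negative, and the Hodge index theorem for $\theta_A-(\tr A)\bar\xi$ gives
\begin{equation}\label{index}
|\sh_A(X)|^2+\theta_A^2\le2\tr A\,\hgt(A).
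\end{equation}

\begin{lemma}\label{shadows}
One has $\sum_T|\sh_T(X)|^2\le8m\,\omega^2/g$.
\end{lemma}
\prf
The algebra $E$ is a product of matrix algebras of size at most $m$ over $\R$, $\C$ or the quaternions, and the involution is the conjugate transpose. So $E^+$ has an orthogonal basis consisting of the matrix units $e_{rr}$ and the elements $ue_{rs}+\bar ue_{sr}$ with $r<s$. Here $u$ runs through at most four units.

For such an element $T$, the square $P=T^2$ is the projection $e_{rr}$ or $e_{rr}+e_{ss}$. One has $\|T\|^2=\tr P$ and $\frac12(P\pm T)\ge0$. Apply (\ref{index}) to these two elements and use the Cauchy--Schwarz inequality. This gives $|\sh_T(X)|^2\le2\|T\|^2\hgt(P)$. Each $e_{rr}$ occurs in at most $4m$ of the projections $P$. So the sum is at most $8m\hgt(1)$, and (\ref{ht1}) completes the proof.
\qed

Since $[\Cer(X),\Cer(X)]=-4h(X)$ and $\sh_T(\Cer(X))=2\sh_T(X)$, we obtain the following.

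\begin{corollary}\label{upper}
If $J$ is modular and $\Cer(X)$ is algebraically trivial, then $|h(X)|\le48\,m\,\omega^2/g$.
\end{corollary}

\section{Modular curves}

\subsection{Reduction to prime power level}
Let $\Ga\subset\SL_2(\Z)$ be a congruence subgroup of index $d$ containing $-1$, and let $X=X_\Ga$ be the compact modular curve. Its Jacobian is modular. We call a sequence of such groups with $d\to\infty$ \emph{standard} if it has one of the following types:
\begin{enumerate}[\rm (A)]
\item $\Ga=\Ga_0(p)$, with $p\to\infty$;
\item $\Ga\supset\Ga(p)$ and $\Ga/\Ga(p)$ has order prime to $p$, with $p\to\infty$;
\item the level of $\Ga$ is a power of a fixed prime $p$.
\end{enumerate}
All asymptotic statements below refer to a standard sequence. In type (C), implied constants may depend on $p$.

\begin{lemma}\label{reduce}
Every infinite set of congruence subgroups containing $-1$ includes a sequence whose members are conjugate to subgroups of the members of a standard sequence.
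\end{lemma}
\prf
Let $U\subset\SL_2(\widehat\Z)$ be the closure of a member and let $U_q$ be its projection to $\SL_2(\Z_q)$. Let $p$ be the largest prime dividing the level.

Suppose that $p$ is unbounded, and let $p\ge5$. The groups $\SL_2(\Z_q)$ with $q<p$ have order prime to $p$, so $U$ contains every pro-$p$ element of $U_p$. Such elements generate $\SL_2(\Z_p)$, and $p$ divides the level, so $U_p$ is a proper subgroup. Its image in $\SL_2(\F_p)$ is then proper as well \cite[IV.3.4]{Ser}. It lies in a Borel subgroup or has order prime to $p$. This gives type (A) or (B).

If $p$ is bounded, we work in a finite product of groups $\SL_2(\Z_q)$. Let $Q_q$ be the kernel of reduction modulo $q$. The intersection of $U$ with $\prod Q_q$ has bounded index in $U$, and it is the product of the pro-$q$ groups $U\cap Q_q$. So $U\cap Q_q$ has bounded index in $U_q$, and for some $q$ its index in $\SL_2(\Z_q)$ is unbounded. This gives type (C).
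\qed

\subsection{Cusps}
Let $w_c$ be the width of the cusp $c$ and let $N$ be the largest width. The widths are powers of $p$ and their sum is $d$.

\begin{lemma}\label{widths}
One has $N\to\infty$ and $\frac1d\sum_cw_c\log w_c\sim\log N$.
\end{lemma}
\prf
In type (A) the widths are $1$ and $p$, and in type (B) they all equal $p$.

In type (C) let $U\subset\SL_2(\Z_p)$ be the closure of $\Ga$. For a primitive $x\in\Z_p^2$ let $u_x(t)$ be the map $y\mapsto y+t\det(x,y)x$. Let $w(x)$ be the least power of $p$ with $u_x(w(x))\in U$. For Haar measure on the primitive vectors, $w(x)$ has the distribution $\frac1d\sum_cw_c\delta_{w_c}$.

Let $\eps>0$. A set of measure at least $\eps$ contains $x_1,x_2,x_3$ such that $\prod_{i<j}\det(x_i,x_j)$ has valuation at most some $a=a(\eps)$. Up to sign, this product is the Jacobian at zero of the map
$$
(t_1,t_2,t_3)\mapsto u_{x_1}(t_1)u_{x_2}(t_2)u_{x_3}(t_3),
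$$
the coordinates on $\SL_2$ being the first three matrix entries. Suppose $w(x_i)\le p^k$ for all $i$, where $k>a$. By Hensel's lemma $U$ contains all matrices congruent to $1$ modulo $p^{k+a}$, so $N\le p^{k+a}$ and $d\le p^{3(k+a)}$. For $\eps=1$ this shows $N\to\infty$. It then shows, for every $\eps$, that the set where $w(x)\le N^{1-\eps}$ eventually has measure less than $\eps$.
\qed

\subsection{Multiplicities}
Let $B$ be the divisor on $X$ which has coefficient $1$ at the cusps, $\frac12$ at the elliptic points of order two, and $\frac23$ at those of order three. Then $2g-2+\deg B=d/6$. Let $b$ be the toric rank of the semistable reduction of $J$ at a place above $p$.

We use the limit multiplicity theorem of Finis and Lapid \cite[Theorem 1.4]{FL} for $\SL_2$, in the following form. For congruence subgroups containing $-1$, with $d\to\infty$, one has $g\sim d/12$. If moreover a fixed prime $\ell$ divides none of the levels, let $T$ be the Hecke operator of ${\rm diag}(\ell,\ell^{-1})\in\SL_2(\Q_\ell)$. Then the eigenvalues of $T$ on $S_2(\Ga)$ are equidistributed for the Plancherel measure, which has no atoms. In particular every eigenvalue has multiplicity $o(g)$.

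\begin{proposition}\label{mult}
One has $\deg B=o(g)$ and $m=o(g)$. In type {\rm(A)} one has $m=1$. In types {\rm(B)} and {\rm(C)} one has $b=o(g)$.
\end{proposition}
\prf
The first claim follows from $g\sim d/12$. The group $\Ga(p^k)$ is conjugate to $\Ga_0(p^{2k})\cap\Ga_1(p^k)$, so only newforms of $p$-power level occur. We use two facts.

First, two planes $H_f$ and $H_{f'}$ are isomorphic if and only if $f'$ is a twist of $f$. Indeed, an isomorphism comes from $\operatorname{Hom}(A_{f'},A_f)\otimes\C$. So the two Galois representations agree on an open subgroup, on which they are irreducible \cite{R1}. Conversely, twisting is induced by correspondences.

Second, $A_f$ has potentially good reduction at $p$ unless $f$ is a twist of a newform $f_0$ on $\Ga_0(p)$ \cite{DR,Ca}. Hence $b$ is at most the sum of the multiplicities in $H_\C$ of the planes $H_{f_0}$, and there are fewer than $p$ forms $f_0$.

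In type (A) there are neither CM forms nor twists, so $m=1$.

In type (B) we have $|\Ga/\Ga(p)|\le\max(2p+2,120)$ by Dickson's classification, so $g\gg p^2$. The newforms occurring on $X(p)$ have level $p$ or $p^2$ and character modulo $p$. They occur twice or once, respectively. A form has at most $p-1$ twists of this kind. The CM forms come from Hecke characters of $\Q(\sqrt{-p})$ of conductor dividing $\sqrt{-p}$, and their number is $O(p^{3/2}\log p)$. So $m=o(g)$.

On $X(p)$ the plane $H_{f_0}$ has multiplicity at most $2+(p-2)=p$. The translates of $f_0$ span the Steinberg representation of $\SL_2(\F_p)$, which has dimension $p$, so they span the holomorphic part of this isotypic component. The multiplicity on $X$ is therefore less than the number of $\Ga$-orbits on ${\mathbb P}^1(\F_p)$. A non-central element fixes at most two points, so by Burnside's formula this number is $O(d/p^2)$. Thus $b\ll d/p$.

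In type (C) fix a prime $\ell\equiv-1\bmod 8p$. It is inert in every imaginary quadratic field unramified outside $p$. If $f$ has character $\chi$, then $T$ acts on $H_f$ by $a_\ell(f)^2\chi(\ell)^{-1}-\ell-1$. This number is invariant under twisting and equals $-\ell-1$ for all the CM forms. So each isotypic component of $H_\C$ lies in one eigenspace of $T$. Hence $m=o(g)$ and $b\le pm=o(g)$.
\qed

\section{The Gross--Schoen height}

\subsection{A formula for $\omega^2$}
The Galois conjugates of $X$, with their maps $j$, belong to groups which are conjugate to $\Ga$ in $\GL_2(\Z/p^k)$. They have the same type, index, genus and widths. The estimates below are therefore uniform in the place $v$.

The rational section
$$
\beta=\frac{(dj)^6}{j^4(j-1728)^3}=\eta^{24}\left(\frac{dq}q\right)^6
$$
of $6\omega$ has the divisor $j^*\infty-6B$. Let $\CL=j^*{\cal O}(1)$, with the metrics $\|1\|_v=1/\max(1,|j|_v)$. Then $\CL^2=0$, and the curvature of $\CL$ is $d\cdot\nu_v$ for a probability measure $\nu_v$. Put
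$$
\psi_v=-\tfrac16\log\|\beta\|_v-\tfrac16\log^+|j|_v.
$$
We apply (\ref{ind}) to the product of $6\omega-\CL$ and $6\omega+\CL$, with the section $\beta\otimes1^{-1}$ of the first factor. The result is
\begin{equation}\label{formula}
\omega^2=\sum_vI_v-\omega[B]-\tfrac16\CL[B],\qquad I_v=\int\psi_v\,\big((2g-2)\mu_v+\tfrac d6\nu_v\big).
\end{equation}

\subsection{The skeleton}
Let $v$ be finite and let $X^{\rm an}$ be the Berkovich curve over $\C_v$, see \cite{BPR}. The skeleton of an annulus $r_1<|t|<r_2$ has length $\log(r_2/r_1)$. Let $\Sigma$ be the fibre of $j$ over the Gauss point. Let $R$ be the smallest connected subgraph of $X^{\rm an}$ containing $\Sigma$ and the minimal skeleton. Its complement is a disjoint union of open discs, and $\tau$ denotes the retraction to $R$. For $x\in R$ of genus $g_x$ and valence $n_x$ put $K(x)=2g_x-2+n_x$. Then $K$ is a divisor of degree $2g-2$, and $K\ge0$ outside $\Sigma$.

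A semistable model with skeleton $R$ defines a continuous metric $\|\cdot\|_0$ on differentials. One has $\|dt/t\|_0=1$ along an edge with annulus coordinate $t$. One has $\|dz\|_0=1$ if $z$ identifies a complementary disc with the open unit disc. By \cite{Z1} the admissible metric at $y$ is
\begin{equation}\label{adm}
\|\cdot\|_v=\|\cdot\|_0\,e^{G(\tau y,\tau y)},\qquad\text{where }G(x,x)\ge0\text{ on }R.
\end{equation}
On $R$ put $\psi^0=-\frac16\log\|\beta\|_0$. Let $\Delta$ be the sum of the outgoing slopes.

\begin{lemma}\label{laplace}
\begin{enumerate}[\rm (a)]
\item One has $|j|\le1$ on $R$. The points $x_c=\tau(c)$, for the cusps $c$, make up $\Sigma$. Further $\nu_v=\frac1d\sum_cw_c\delta_{x_c}$ and $\psi^0(x_c)=-\log|w_c|_v$.
\item One has $\Delta\psi^0=K+\tau_*B-\frac d6\nu_v$, and $\psi^0\le-\log|N|_v$ on $R$.
\end{enumerate}
\end{lemma}
\prf
By Tate uniformization the locus $|j|>1$ is a disjoint union of open unit discs, one for each cusp, with coordinate $t=q^{1/w_c}$. These discs do not meet $R$, and their boundary points form $\Sigma$. On such a disc $j$ has degree $w_c$ and $\beta=w_c^6\eta^{24}(dt/t)^6$. Letting $|t|\to1$ gives (a).

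The reduction of $\beta$, suitably scaled, is a logarithmic six-fold differential on each component of the model. Counting its zeros gives $6\Delta\psi^0=6K-\tau_*\dv\beta$, compare \cite{BN}. Since $\tau_*j^*\infty=d\cdot\nu_v$, this is the formula in (b). It shows that $\psi^0$ is subharmonic outside $\Sigma$, so its maximum is taken on $\Sigma$.
\qed

If $v\nmid p$, then $X$ has a smooth model finite over the $j$-line \cite{KM}. So $R$ is a point and $I_v=\varphi_v=0$. Until the end of Section \ref{res} we assume that $v\mid p$.

For a point $x$ of type 2 or 3 with $|j|\le1$, let $e^{-\rho(x)}$ be the radius of the disc $j(x)$. Thus $\rho$ vanishes exactly on $\Sigma$. On an annulus write $j=\sum a_it^i$. Along its skeleton one has
$$
e^{-\rho}=\max_{i\ne0}|a_it^i|,\qquad\|dj\|_0=\max_i|ia_it^i|.
$$
So $\rho$ is concave there, and the absolute value $n$ of its slope is a positive integer. In particular the length of a path is at most the total variation of $\rho$ along it. On the edges of $R$, the function $\delta=-\log\|dj\|_0-\rho$ is the logarithmic different of \cite{CTT}. The two formulas above show that
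\begin{equation}\label{diff}
0\le\delta\le\log n.
\end{equation}
The \emph{core} of $R$ is the smallest connected subgraph containing $\Sigma$ and all cycles. The rest of $R$ consists of trees attached to the core.

\begin{lemma}\label{depth}
Put $\Lambda=3\log N+9$.
\begin{enumerate}[\rm (a)]
\item On $R$ one has $\psi^0\ge-3$ and $\dist(x,\Sigma)\le\rho(x)\le\Lambda$.
\item Every point of $R$ has distance at most $8$ from the core.
\end{enumerate}
\end{lemma}
\prf
Put $\lambda_0=-\log|j|$ and $\lambda_1=-\log|j-1728|$. Then
$$
\psi^0=\rho+\delta-\tfrac23\lambda_0-\tfrac12\lambda_1.
$$
Both $\lambda_i$ are at most $\rho$, and one of them is at most $c_0=-\log|1728|_v\le\log64$. Hence $\psi^0\ge\rho/3-3$, and Lemma \ref{laplace} gives $\rho\le\Lambda$. The segment from $j(x)$ to the Gauss point lifts to a path from $x$ to $\Sigma$, which has length at most $\rho(x)$. This proves (a).

For (b), move away from the core along one of the trees. Summing $\Delta\psi^0\ge0$ over the part of the tree which lies ahead shows that $\psi^0$ does not increase. The preimage under $\tau$ of that part is an affinoid with a single boundary point. By the maximum principle for the functions $j-a$, the function $\rho$ does not decrease, so it has slope $n$.

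The part of the path with $\rho\le c_0$ has length less than $5$. Once $\rho>c_0$, the disc $j(x)$ contains at most one of $0$ and $1728$. So one $\lambda_i$ has slope zero and the other has slope at most $n$. With (\ref{diff}) we get $\delta'\le-n/3\le-e^\delta/3$, that is, $(e^{-\delta})'\ge\frac13$. As $e^{-\delta}$ is continuous with values in $(0,1]$, this part has length at most $3$.
\qed

\subsection{Resistances}\label{res}
Let $r(x,y)$ be the effective resistance in $R$. Let $r_\Sigma(x)$ be the resistance between $x$ and the set $\Sigma$ contracted to a point. We recall from \cite{DR} that the minimal skeleton of $X_0(p)$, for large $p$, consists of two distinct points $x_\infty,x_0$ joined by one edge for each supersingular $j$-invariant. That edge lies over the corresponding residue disc. All edges have length $\log p$, except for at most two, of length at most $3\log p$. The points $x_\infty,x_0$ over the Gauss point are distinct for every $p$.

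\begin{lemma}\label{igusa}
For $x,y\in\Sigma$ one has $r(x,y)=O(1)$.
\end{lemma}
\prf
Take a path from $x_\infty$ to $x_0$ in $X_0(p)^{\rm an}$, along which $\rho$ has variation $L$. Choose $k\ge1$ with $\Ga\supset\Ga(p^k)$. The group $\SL_2(\Z/p^k)$ acts transitively on the fibre of $X(p^k)^{\rm an}$ over the Gauss point. Let $U^\pm$ be its upper and lower unipotent subgroups. Then $U^+$ fixes the boundary point $\tilde x$ of the disc around the cusp $\infty$.

Lift the path to $X(p^k)^{\rm an}$, starting at $\tilde x$. It ends at a point $\ga\tilde x$, and the lower left entry of $\ga$ is a unit because $x_0\ne x_\infty$. So $\ga U^+\ga^{-1}$ is conjugate to $U^-$ under $U^+$. Since $\SL_2(\Z/p^k)=U^+U^-U^+U^-$, we get
$$
\SL_2(\Z/p^k)=U^+\ga\,U^+\ga^{-1}U^+\ga\,U^+\ga^{-1}U^+.
$$
Therefore any two points of the fibre are joined by four translates of the lifted path. Projecting to $X^{\rm an}$, we join $x$ and $y$ by a path of variation, and hence of length, at most $4L$. After removing backtracking it lies in $R$. This settles type (C).

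For large $p$ we use each supersingular edge in turn. By the concavity of $\rho$ and Lemma \ref{depth} for $X_0(p)$, we have $L\le2(3\log p+9)$. The resulting paths lie over different residue discs, so they have no edge in common. There are $\gg p$ of them, and so $r(x,y)\ll(\log p)/p$.
\qed

\begin{lemma}\label{spread}
One has $\int r_\Sigma\,d\mu_v\le(\frac14+o(1))\log N$.
\end{lemma}
\prf
By \cite{Z1}, the measure $g\mu_v$ is the sum of $\sum g_x\delta_x$ and a measure of total mass $b$ which gives each edge mass at most one. In type (A) all $g_x$ vanish, and $r_\Sigma$ is at most a quarter of the length on each edge. This gives the claim.

In types (B) and (C) we show that the integral is $o(\log N)$. We have $b=o(g)$ and $r_\Sigma\le\Lambda$, and $g_x\le K(x)$ outside $\Sigma$. So it is enough to prove that $\sum_xK(x)r_\Sigma(x)=o(g\log N)$.

Let $G_\Sigma(x,y)\ge0$ be the Green function which vanishes on $\Sigma$. It satisfies $G_\Sigma(x,y)\ge r_\Sigma(x)-\dist(x,y)$. The function $\log N-\psi^0$ is non-negative on $\Sigma$, and its Laplacian is at most $-K$ elsewhere. Hence
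$$
\sum_{y\notin\Sigma}G_\Sigma(x,y)K(y)\le\log N-\psi^0(x)\le\log N+3.
$$
Let $S\subset R\setminus\Sigma$ have diameter at most $D$. Then $K(S)(r_\Sigma(x)-D)\le\log N+3$ for all $x\in S$, and so
\begin{equation}\label{cluster}
\sum_{x\in S}K(x)r_\Sigma(x)\le\log N+3+DK(S).
\end{equation}

Take as vertices of the core the points of $\Sigma$ and its branch points. All its leaves lie in $\Sigma$ and its Betti number is $b$, so it has at most $3(b+|\Sigma|)$ edges. This is $o(g)$, because $|\Sigma|\le\deg B$. By Lemma \ref{depth}(a), each edge has length at most $2\Lambda$.

Fix an integer $n$, cut each edge into $n$ equal pieces, and add the attached trees to the pieces. By Lemma \ref{depth}(b), this partitions $R\setminus\Sigma$ into $o(g)$ sets of diameter at most $2\Lambda/n+16$. The mass of $K$ outside $\Sigma$ is at most $2g-2+|\Sigma|$. Summing (\ref{cluster}), we get the bound $o(g\log N)+O(g\log N/n)$. As $n$ is arbitrary, the claim follows.
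\qed

\begin{proposition}\label{finite}
For $v\mid p$ one has
$$
I_v\ge(\tfrac32-o(1))\,g\log N,\qquad\varphi_v\le(\tfrac58+o(1))\,g\log N.
$$
\end{proposition}
\prf
The number $\sqrt{r(x,y)}$ is the energy norm of $\delta_x-\delta_y$. Further, $\sqrt{r_\Sigma(y)}$ is the distance in this norm from $\delta_y$ to a probability measure on $\Sigma$. So Lemma \ref{igusa} gives $\sqrt{r(x,y)}\le\sqrt{r_\Sigma(y)}+O(1)$ for $x\in\Sigma$. Since $r(x,y)=G(x,x)+G(y,y)-2G(x,y)$, Lemma \ref{spread} yields
$$
\int G(x,x)\,d\nu_v+\int G(y,y)\,d\mu_v=\iint r\,d\nu_v\,d\mu_v\le(\tfrac14+o(1))\log N.
$$
Both terms on the left are non-negative. The bound for $\varphi_v$ now follows from (\ref{phifin}).

On $R$ we have $\psi_v(x)=\psi^0(x)-G(x,x)$. By Lemmas \ref{widths} and \ref{laplace}, $\int\psi^0d\nu_v\sim\log N$, and by Lemma \ref{depth}, $\int\psi^0d\mu_v\ge-3$. As $2g-2$ and $d/6$ are both asymptotic to $2g$, we get $I_v\ge2g(1-\frac14-o(1))\log N$.
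\qed

\subsection{The infinite places}
Rough bounds are enough here. For much finer results on Green functions of modular curves see \cite{Br,JKSS}.

\begin{proposition}\label{infinite}
At an infinite place one has $I_v\ge-O(g)$ and $\varphi_v\le O(g)$.
\end{proposition}
\prf
Let $dA$ be the hyperbolic area, and let $\ga$ always run through $\Ga/\pm1$. The curve is tiled by $d$ copies of the standard fundamental domain, each attached to a cusp $c$. On such a copy let $Y$ be the imaginary part in the standard domain, and put $\kappa=1+Y/w_c$. The number of $\ga$ with $\dist(z,\ga z)\le4$ is $O(\kappa(z))$.

The density of $g\mu_v$ at $z=x+iy$ is the supremum of $|f(z)|^2y^2$ over the cusp forms $f$ of weight two and norm one. By the mean value inequality it is $O(\kappa)$. Using this for $Y\le w_c$, and the Schwarz lemma at the cusp for $Y\ge w_c$, we find
\begin{equation}\label{berg}
g\mu_v\ll e^{-\kappa}dA.
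\end{equation}

Let $\sigma_z$ be the uniform probability measure on the hyperbolic circle of radius one about $z$. Let $u$ be a smooth function on $X$ with $\int u\,dA=0$ and Dirichlet integral $1$. Selberg's theorem \cite{Sel} gives $\int|u|^2dA\le16/3$. The trace inequality on the disc of radius one gives $|\sigma_z(u)|^2\ll\kappa(z)$, and (\ref{berg}) gives $|\mu_v(u)|\ll1$. Up to a constant factor, $G(\sigma_z,\sigma_z)$ is the supremum of $|\sigma_z(u)-\mu_v(u)|^2$. By the Cauchy--Schwarz inequality, $G(\sigma_z,\sigma_{z'})\ll\kappa(z)+\kappa(z')$.

Let $k(z,z')=\log^+\big(\tanh\frac12/\tanh\frac{\dist(z,z')}2\big)$ be the Green function of the disc of radius one. We apply Jensen's formula in each variable and drop the terms involving $\mu_v$, which are negative. This gives
$$
G(z,z')\le G(\sigma_z,\sigma_{z'})+\sum_\ga k(z,\ga z')+\sum_\ga\int k(\zeta,\ga z')\,d\sigma_z(\zeta).
$$
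The last sum has $O(\kappa(z))$ non-zero terms, and they are bounded. So
\begin{equation}\label{green}
G(z,z')\le\sum_\ga k(z,\ga z')+O\big(\kappa(z)+\kappa(z')\big).
\end{equation}

The measure which defines $\varphi_v$ has the marginals $g\mu_v$. It is also bounded by $g\mu_v\times g\mu_v$, and hence by $O(dA\times dA)$. So the error term in (\ref{green}) contributes $O(\int\kappa\,g\,d\mu_v)=O(d)$, and the sum contributes $O(d)$ by unfolding. Thus $\varphi_v\le O(g)$.

Next, $\log\|dz\|_v$ is the limit of $G(z,z')+\log|z-z'|$ as $z'\to z$. Also $y^6|\eta^{24}|\max(1,|j|)\ll Y^6$. Therefore (\ref{green}) gives
$$
\psi_v(z)\ge-\log Y-\sum_{\ga\ne1}k(z,\ga z)-O(\kappa(z)).
$$
For large $Y$ only translations by multiples of $w_c$ occur in the sum, which is then $O(\kappa)$. For bounded $Y$ it is at most the corresponding sum for $\SL_2(\Z)$, which has only logarithmic singularities, at $j=0$ and $j=1728$. So on each tile the right hand side has bounded integral against $e^{-\kappa}dA$. It is also bounded on the support $|j|=1$ of $\nu_v$. Hence $I_v\ge-O(g)$.
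\qed

\subsection{The lower bound}
\begin{lemma}\label{points}
If $P$ is a cusp or an elliptic point, then $\omega[P]\le3\log N+O(1)$.
\end{lemma}
\prf
Put $t=q^{1/w_P}$ at a cusp and $t=j-j(P)$ at an elliptic point. Then $dt$ is a non-zero algebraic cotangent vector at $P$, and $\omega[P]=-\sum_v\log\|dt\|_v$.

Let $v$ be finite. At a cusp $\|dt\|_0=1$, so $\|dt\|_v\ge1$ by (\ref{adm}). An elliptic point lies in a complementary disc of $R$ which contains no cusp. Let $z$ be a coordinate on this disc with $z(P)=0$, and put $a=(dj/dz)(P)$. The function $(dz)^6/\beta$ is analytic on the disc. By Lemma \ref{laplace} its supremum is $e^{6\psi^0(\tau P)}\le|N|_v^{-6}$. Its first non-zero Taylor coefficient is $-1728^3a^{-2}$ or $1728^4a^{-3}$. In both cases Cauchy's inequality gives $\|dt\|_v\ge|a|_v\ge|1728^2N^3|_v$. So the finite places contribute at most $3\log N+O(1)$.

Let $v$ be infinite. Then $t$ maps a neighbourhood of $P$ isomorphically onto the disc $|t|<2\eps$, where $2\eps=e^{-2\pi}$. The measure $g\mu_v$ is at most the Bergman measure of this disc, so it has bounded density on $|t|\le\eps$. Let $\sigma$ be the uniform probability measure on $|t|=\eps$. Jensen's formula for $G(t,t')+\log|t-t'|$ in both variables gives
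$$
\log\|dt\|_v=G(\sigma,\sigma)+\log\eps-2\int_{|t|<\eps}\log\frac\eps{|t|}\,d\mu_v\ge-O(1),
$$
because $G(\sigma,\sigma)\ge0$.
\qed

\begin{theorem}\label{lower}
For all but finitely many members of a standard sequence one has $h(X)\ge\frac12\omega^2>0$.
\end{theorem}
\prf
We have $\deg B=o(g)$ and $\CL[B]\le\deg B\,\log1728$. By Lemma \ref{points}, $\omega[B]\le o(g\log N)$. As $N\to\infty$, formula (\ref{formula}) and Propositions \ref{finite} and \ref{infinite} give
$$
\omega^2\ge(\tfrac32-o(1))\,g\log N,\qquad\sum_v\varphi_v\le(\tfrac58+o(1))\,g\log N.
$$
By (\ref{zhang}) it follows that $h(X)\ge(\frac7{12}-o(1))\,\omega^2$.
\qed

\section{Griffiths groups}

\subsection{Infinite order}
\begin{theorem}\label{main}
For all but finitely many congruence subgroups $\Ga\subset\SL_2(\Z)$, the Ceresa cycle of $X_\Ga$ has infinite order modulo algebraic equivalence. The same holds for the Gross--Schoen cycle on $X_\Ga^3$.
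\end{theorem}
\prf
We may assume $-1\in\Ga$. Suppose that $\Cer(X_\Ga)$ is algebraically trivial for infinitely many $\Ga$. This property passes to quotient curves, so by Lemma \ref{reduce} it holds along a standard sequence. Theorem \ref{lower} and Corollary \ref{upper} then give
$$
0<\tfrac12\omega^2\le h(X)\le48\,\frac mg\,\omega^2.
$$
This contradicts $m=o(g)$.

Let $X=\sum X_s$ be the Beauville decomposition. By \cite[Theorem 1.5.5]{Z3}, the Gross--Schoen cycle maps to $\sum_{s\ge1}(3^{s+2}-3\cdot2^{s+2}+3)X_s$ on $J$. If it is algebraically trivial, then so is every $X_s$ with $s\ge1$, and so is $\Cer(X)=2\sum_{s\ \rm odd}X_s$.
\qed

\subsection{Hecke translates}
Let $X=X_0(p)$ and let $\mathbb T$ be the Hecke algebra. One knows that $\End(J)\otimes\Q=\mathbb T_\Q$ is a product of totally real fields \cite{R0}. So $E=E^+=\R e_1\oplus\dots\oplus\R e_g$, with idempotents $e_i$ of trace one.

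\begin{theorem}\label{rank}
There is $c>0$ such that, for all large primes $p$, the cycles $A_*\Cer(X_0(p))$ with $A\in\mathbb T$ generate a subgroup of rank at least $cp$ in the Griffiths group of $J_0(p)$.
\end{theorem}
\prf
Put $Z=\Cer(X)$. For a formal rational combination $u=\sum c_A[A]$ of elements of $\mathbb T$ put
$$
Z_u=\sum c_A\,A_*Z,\qquad\bar u=\sum c_A\,A\otimes A\otimes A.
$$
The map $u\mapsto\bar u$ is a ring homomorphism onto the algebra $\CS$ of symmetric tensors in $\mathbb T_\Q^{\otimes3}$. The $u$ for which $Z_u$ is algebraically trivial form an ideal. Its image in the semisimple algebra $\CS$ is generated by an idempotent $\eps=\bar u$, with $Z_u$ algebraically trivial. Write $\eps=\sum\eps_{ijk}\,e_i\otimes e_j\otimes e_k$ with $\eps_{ijk}\in\{0,1\}$, and let $M$ be the number of triples with $\eps_{ijk}=0$. The rank in question is at least $\dim\CS/\eps\CS\ge M/6$.

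Define a linear form on $E^{\otimes3}$ by $\lambda(A_1\otimes A_2\otimes A_3)=\CP_{A_1}\CP_{A_2}\CP_{A_3}[Z\times Z]$. The projection formula gives
$$
[A_*Z,A'_*Z]=\CP_{AA'}^3[Z\times Z],\qquad\sh_T(A_*Z)=A\sh_{A^2T}(Z).
$$
Hence $[Z_u,Z_u]=\lambda(\eps^2)=\lambda(\eps)$. Further, $\sh_{e_i}(Z_u)=\sum_k\eps_{iik}\,e_k\sh_{e_i}(Z)$ is an orthogonal projection of $\sh_{e_i}(Z)$. As $m=1$, Theorem \ref{crit} and Lemma \ref{shadows} give $|\lambda(\eps)|\ll\omega^2/g$. On the other hand, $|\lambda(1)|=4h(X)\ge2\omega^2$ by Theorem \ref{lower}. So $|\lambda(1-\eps)|\ge\omega^2$ for large $p$.

It remains to bound a single term. Let $P$ be the sum of the distinct elements among $e_i,e_j,e_k$, and put $Q=p_1^*\Theta_P+p_2^*\Theta_P$. The bundles $Q\pm\CP_{e_l}$ are nef for $l=i,j,k$. Writing $2\CP_{e_l}$ as their difference and expanding, we get from (\ref{index}) and (\ref{ht1}) that
$$
|\lambda(e_i\otimes e_j\otimes e_k)|\le4\,Q^3[X\times X]=24\,(\tr P)\,\theta_P^2\ll\hgt(1)\le\omega^2/g.
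$$
Therefore $M\gg g\gg p$.
\qed

{\bf Remark.} The following questions are not answered here.
\begin{itemize}
\item Which are the exceptions in Theorem \ref{main}? They include the hyperelliptic modular curves, and we have not made the bound explicit.
\item Is the Abel--Jacobi image still non-torsion modulo the algebraic part of the intermediate Jacobian? A height argument does not show this.
\item Does the theorem hold for compact Shimura curves? Our lower bound for the height uses the cusps.
\end{itemize}

\end{document}
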